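\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newenvironment{proof}{\par\noindent{\em Proof:} }{\hfill$\rule{2mm}{2mm}$\par\vspace{3mm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\bf Chiral symmetry breaking for Hamiltonian QCD\\ on an infinite lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hamiltonian QCD on $\Z^3$, with dynamical $SU(3)$ gluons and a massless naive Dirac quark field, breaks its continuous chiral symmetry spontaneously at every sufficiently large finite coupling. For the dynamics of Grundling and Rudolph, with the Kogut--Susskind coefficients, we obtain a manifold $U(4)/(U(2)\times U(2))$ of distinct regular ground states. These satisfy the Gauss law and have a nonzero chiral condensate. In each of them the pion channel has no mass gap, whereas baryons are massive. Chiral long range order persists at low positive temperature. The results extend to $SU(N)$, $N\geq3$, with any even number $M\leq2N$ of staggered flavours. The main step is an infrared bound for quark bilinears smeared in imaginary time, obtained from the commuting Casimir operators which describe the history of the colour flux on a link.
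\end{abstract}

\section{Introduction}

In \cite{GR}, Grundling and Rudolph constructed the time evolution of Hamiltonian QCD on an infinite lattice, and showed that it has regular gauge invariant ground states. The first problem which they left open is to decide whether the ground state is unique, and to find its properties. For massless quarks this is the problem of chiral symmetry breaking. Physicists expect a degenerate vacuum with $\la\bar\Psi\Psi\ra\neq0$, massless pions, and nucleons which have a mass although their constituents have none.

At strong coupling, this picture was derived heuristically by Smit \cite{Sm}; see also \cite{SDQW,GP}. Second order perturbation theory produces a quantum antiferromagnet, which is then treated by mean field and spin wave methods. As the antiferromagnet has no gap, the stability theory of gapped ground states gives no control over the neglected terms.

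Here we treat the full Hamiltonian, with its electric, magnetic and quark terms, and with no truncation of the link Hilbert spaces. Let the gauge group be $SU(3)$, let $a$ be the lattice spacing, and take one naive Dirac field as in \cite{GR}. For every sufficiently large finite coupling $g$ we prove the following.
\begin{itemize}
\item For massless quarks, $\bar\Psi\Psi$ has long range order at all temperatures below $c/(g^2a)$ (Theorem~\ref{LRO}).
\item A physical state of baryon number $B$ has energy at least $c|B|/(g^2a)$ above the ground state. This is uniform in the volume and includes quark mass zero (Theorem~\ref{Gap}).
\item On the infinite lattice, the chiral group $U(4)$ of the massless model is broken to $U(2)\times U(2)$ in regular ground states which satisfy the Gauss law. For small quark mass $m_q\geq0$, the lowest energy $\epsilon(p)$ in the pion channel at lattice momentum $p$ satisfies
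\[
\epsilon(p)^2\leq C\Big(\frac{|p|^2}{(g^2a)^2}+\frac{m_q}{g^2a}\Big)
\]
(Theorem~\ref{Main}).
\end{itemize}
The order parameter is thus nonzero, and the ratio of the pion threshold to the baryon threshold tends to zero with $m_q$. We make no claim about weak coupling or the continuum limit.

The closest earlier result for a gauge theory is that of Salmhofer and Seiler \cite{SS}. They proved chiral long range order for Euclidean $U(N)$ theories with one staggered flavour and $N\leq4$, at infinite coupling, where the links can be integrated out one by one. In the Hamiltonian framework, Goto and Koma \cite{GK1,GK2} proved symmetry breaking and the existence of Goldstone modes for Nambu--Jona-Lasinio models. These have no gauge field, and the infrared bound comes from a four-fermion interaction between neighbouring sites. Mishra and Senthilkumar \cite{MS} recently proved N\'eel order for the Hubbard model at strong coupling, which has no such interaction, by a multiscale method that we do not use. We know of no earlier proof of continuous chiral symmetry breaking for a Hamiltonian gauge theory.

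Our argument follows the scheme of infrared bounds \cite{FSS,DLS}, with the sum rule of Kennedy, Lieb and Shastry \cite{KLS}. The difficulty is that the QCD Hamiltonian has no term quadratic in the order parameter, so there is no square to complete. We observe instead that a quark bilinear, smeared in imaginary time and placed next to a reflection plane, acts as an annihilation operator for pairs of quark hops across that plane. The norm of the corresponding creation operator, applied to the vacuum, gives an infrared bound. The creation operator is unbounded, since it changes the nonabelian flux on a link, and Lemma~\ref{Create} is the estimate which controls it. As $g\to\infty$, the resulting constant approaches that of the effective antiferromagnet. This precision is what allows us to reach three colours.

In Sect.~\ref{Model} we state the model and collect the consequences of determinant positivity and of perturbation theory. Sect.~\ref{Order} contains the infrared bound and the proof of long range order. The baryon gap is proved in Sect.~\ref{Baryon}, and in Sect.~\ref{Infinite} we pass to the infinite lattice. Two elementary lemmas are left to the Appendix.

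\section{The Model}\label{Model}

\subsection{The Hamiltonian on a finite lattice.}

Let $G=SU(N)$ with $N\geq3$, and let $M\geq2$ be even. Let $\Lambda=(\Z/L\Z)^3$, where $L\geq8$ is a multiple of $4$. At each site there are fermion operators $\psi_{xa\alpha}$, with colour $a\leq N$ and flavour $\alpha\leq M$. The Hilbert space is
\[
\cH=\cH_{\rm Fock}\otimes\bigotimes_\ell L^2(G),
\]
with one factor for each link $\ell=xy$. The link matrices $U_{xy}=U_{yx}^*$ act by multiplication. Let $\Delta_\ell\geq0$ be the Casimir operator of the link, normalized to be $1$ on the defining representation, and let $P_\ell$ project onto the constant functions. Then $\Delta_\ell\geq1-P_\ell$.

For an $M\times M$ matrix $\Gamma$ put
\[
S_x(\Gamma)=\sum_{a,\alpha,\alpha'}\psi^*_{xa\alpha}\Gamma_{\alpha\alpha'}\psi_{xa\alpha'}-\frac N2\tr\Gamma,
\qquad n_x=S_x(1),\qquad \cN=\sum_xn_x .
\]
Let $\Gamma_0$ be diagonal, with $M/2$ entries $1$ and $M/2$ entries $-1$. Write $(-1)^x=(-1)^{x_1+x_2+x_3}$. The Hamiltonian is
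\begin{gather}
H=H_0+t\sum_\ell v_\ell-\kappa\sum_{\square}\big(\tr U_\square+\tr U_\square^*\big)+m\,\cO,\label{H}\\
H_0=\sum_\ell\Delta_\ell,\qquad v_{xy}=i\eta_{xy}\,\psi_x^*U_{xy}\psi_y+{\rm h.c.},\qquad
\cO=\sum_x(-1)^xS_x(\Gamma_0).\nonumber
\end{gather}
Here $U_\square$ is the product around a plaquette, $t>0$, and $\kappa=2C_Ft^2$ with $C_F=(N^2-1)/(2N)$. The signs are $\eta_{x,x+e_j}=(-1)^{x_1+\dots+x_{j-1}}$ and $\eta_{yx}=-\eta_{xy}$. We reverse them on one layer of links in each direction, so that the quarks are antiperiodic. The product of the $\eta_{xy}$ is then $-1$ around each plaquette and around each straight loop winding once round the torus.

To see that this is lattice QCD, take $N_f$ Dirac fields $\Psi$ and the Hamiltonian of Kogut and Susskind \cite{KS} with naive quarks:
\begin{align}
H_{\rm QCD}={}&\frac{g^2}{2a}\sum_\ell E_\ell^2-\frac1{g^2a}\sum_\square\big(\tr U_\square+\tr U_\square^*\big)\nonumber\\
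&+\frac1{2a}\sum_{x,j}\big(i\Psi_x^*\alpha_jU_{x,x+e_j}\Psi_{x+e_j}+{\rm h.c.}\big)+m_q\sum_x\bar\Psi_x\Psi_x ,\label{QCD}
\end{align}
where $\alpha_j=\gamma^0\gamma^j$ and $E_\ell^2=C_F\Delta_\ell$. The usual substitution $\Psi_x=\alpha_1^{x_1}\alpha_2^{x_2}\alpha_3^{x_3}\psi_x$ gives $H_{\rm QCD}=e_0H$, with
\[
M=4N_f,\quad \Gamma_0=\gamma^0\otimes1,\quad e_0=\frac{g^2C_F}{2a},\quad t=\frac1{g^2C_F},\quad m=\frac{m_q}{e_0},
\]
and $\bar\Psi_x\Psi_x=(-1)^xS_x(\Gamma_0)$. The Hamiltonian displayed in \cite{GR} consists of the same four terms with $N_f=1$, but with other constants, including the opposite sign of the magnetic term. The construction of the dynamics there is independent of these constants. We need the standard sign in (\ref{QCD}).

The gauge group $G^\Lambda$ acts by unitaries $W_\zeta$ commuting with $H$. On a link the action is $\varphi(U_{xy})\mapsto\varphi(\zeta_x^{-1}U_{xy}\zeta_y)$. The Gauss law selects the range $\cH_G$ of $P_G=\int W_\zeta\,d\zeta$, on which $\cN/N$ is the baryon number. We write
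\[
\Tr_G=\Tr(P_G\,\cdot\,),\qquad Z=\Tr_Ge^{-\beta H},\qquad \omega(A)=Z^{-1}\Tr_G(e^{-\beta H}A).
\]

For $m=0$ the flavour rotations $U(M)$ commute with $H$. This is the chiral symmetry. A mass reduces it to $U(M/2)\times U(M/2)$. Every symmetry of the cubic lattice preserves the loop products of $\eta$. It therefore becomes a symmetry of $H$ when combined with signs $\psi_x\mapsto\pm\psi_x$ and, if $m\neq0$ and the sublattices are exchanged, with a flavour rotation reversing $\Gamma_0$.

Unless stated otherwise, $t$ is small and $0\leq m\leq t^3$. The constants $C,c>0$ depend only on $N$ and $M$.

\subsection{Positivity and the Gauss law.}

The first lemma is the Hamiltonian form of the determinant positivity used in \cite{We,VW}. Let $E_0$ be the lowest eigenvalue of $H$ on the whole space $\cH$.

\begin{Lemma}\label{Pos}
For all real $t,\kappa,m$ the following hold.
\begin{itemize}
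\item[(i)] $\Tr(W_\zeta e^{-\beta H})\geq0$ for all $\zeta$. This remains true if a link is deleted, together with all terms containing it.
\item[(ii)] $E_0$ is attained on $\cH_G$.
\item[(iii)] The trace of $e^{-\beta H}$ over the isotypic subspace of an irreducible representation of $G^\Lambda$ of dimension $d$ is at most $d^2Z$.
\item[(iv)] If $m=0$, then $\omega\big((\sum_x(-1)^xn_x)^2\big)\leq\omega(\cO^2)$.
\end{itemize}
\end{Lemma}
\begin{proof}
Apply the Feynman--Kac formula for $H_0$. For a fixed path of the links, the Fock trace factorizes over flavours as $D(m)^{M/2}D(-m)^{M/2}$, and the remaining weight is positive. Here $D(m)$ is the trace for one flavour with mass term $m\cO_\alpha$, where $\cO_\alpha=\sum_{x,a}(-1)^x(\psi^*_{xa\alpha}\psi_{xa\alpha}-\frac12)$. The antilinear automorphism $\psi_x\mapsto(-1)^x\psi_x^*$ fixes the hopping terms and the gauge unitaries, and reverses $\cO_\alpha$. Hence $D(-m)=\overline{D(m)}$, which gives (i).

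Letting $\beta\to\infty$, we see that the character of the lowest eigenspace is nonnegative. It is continuous and positive at the identity, so its integral is positive. This is (ii). The isotypic projection is $\int f(\zeta)W_\zeta\,d\zeta$ with $|f|\leq d^2$, which gives (iii).

For (iv), $D=D(0)$ is real, and the one-flavour trace $D'$ with an insertion of $\cO_\alpha$ is imaginary. For $\alpha\neq\alpha'$ the number $b=\omega(\cO_\alpha\cO_{\alpha'})$ is an integral of $D^{M-2}D'^2$ against a positive measure, so $b\leq0$. The two sides of (iv) are $M\omega(\cO_1^2)+M(M-1)b$ and $M\omega(\cO_1^2)-Mb$.
\end{proof}

Let $A_1,\dots,A_k$, $k\leq4$, be quark operators or their commutators with $H$. They take $\cH_G$ through a bounded number of gauge representations, of bounded dimension. So (iii) and H\"older's inequality for Schatten norms give, for $s_j\geq0$ with $0<s=\sum s_j\leq\beta$,
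\begin{equation}\label{Holder}
\big\|e^{-s_0H}A_1e^{-s_1H}\cdots A_ke^{-s_kH}P_G\big\|_{\beta/s}\leq CZ^{s/\beta}\prod_j\|A_j\| .
\end{equation}

\subsection{The effective antiferromagnet.}

Since $P_\ell v_\ell P_\ell=0$, we have $\pm tv_\ell\leq\frac12\Delta_\ell+Ct^2$. The vector with no quarks and no flux has expected energy zero. Thus
\begin{equation}\label{crude}
H_0\leq2H+Ct^2|\Lambda|,\qquad E_0\leq0 .
\end{equation}
Let $T^0=M^{-1/2}1,T^1,\dots,T^{M^2-1}$ be an orthonormal basis of the Hermitian $M\times M$ matrices, and put
\[
S_x\cdot S_y=\sum_{r\geq0}S_x(T^r)S_y(T^r),\qquad
H_{\rm eff}=J\sum_{xy}\Big(S_x\cdot S_y-\frac{MN^2}4\Big),\qquad J=\frac{2t^2}N .
\]
This is the antiferromagnet of \cite{Sm}. We compare it with $H$ by the Schrieffer--Wolff rotation
\[
Y=e^{tA},\qquad A=\sum_\ell A_\ell,\qquad A_\ell=v_\ell P_\ell-P_\ell v_\ell .
\]
The unitary $Y$ commutes with all the symmetries above. If $X$ is a bounded operator on a bounded number of sites and links, then $\|Y^*XY-X\|\leq Ct\|X\|$.

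\begin{Lemma}\label{SW}
We have $YHY^*=H_0+H_{\rm eff}+R$, where
\[
\pm R\leq CtH_0+Ct^3|\Lambda| .
\]
The same bound holds for the selfadjoint part of $[S^*,[R,S]]$, if $S=\sum_xf_xS_x(\Gamma)$ with $|f_x|\leq1$ and $\|\Gamma\|\leq1$.
\end{Lemma}
\begin{proof}
We have $[A,H_0]=-\sum v'_\ell$, where $v'_\ell=v_\ell P_\ell+P_\ell v_\ell$. Expand $YHY^*$ in nested commutators. Apart from $H_0$, the terms up to second order are the magnetic term and
\[
t\sum_\ell(1-P_\ell)v_\ell(1-P_\ell)+t^2\sum_{\ell,\ell'}[A_\ell,v_{\ell'}-\tfrac12v'_{\ell'}] .
\]
The first sum lies between $\pm CtH_0$. In the second sum only links with a common site contribute. The compression of a term by $P_\ell$ vanishes if $\ell\neq\ell'$. If $\ell=\ell'=xy$, it is
\[
-t^2P_\ell v_\ell^2P_\ell=J\big(S_x\cdot S_y-MN^2/4\big)P_\ell .
\]
Here we used $\int U_{ab}\overline{U_{cd}}\,dU=\delta_{ac}\delta_{bd}/N$ and, as $N\geq3$, $\int U_{ab}U_{cd}\,dU=0$.

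After subtraction of $H_{\rm eff}$, each second order term $X$, including each plaquette term, therefore satisfies $\|X\|\leq Ct^2$ and $PXP=0$, where $P$ is the product of the $P_\ell$ over its links. Hence $\pm X\leq Ct(1-P)+Ct^3$.

Count the mass term as being of third order. The terms of order $n\geq3$ have supports of size at most $Cn$, and their norms sum to at most $(Ct)^n|\Lambda|$. Indeed, the number of connected commutators of length $j$ starting from a given term is at most $C^jj!$. This proves the first bound.

Finally, $S$ commutes with all $P_\ell$, and the double commutator multiplies the norm of a term of order $n$ by at most $Cn^2$. So the same argument applies to it.
\end{proof}

Let $E_{\rm eff}$ be the lowest eigenvalue of $H_{\rm eff}$ on $\cH_{\rm Fock}$. Trial vectors without flux give
\begin{equation}\label{upper}
E_0\leq E_{\rm eff}+Ct^3|\Lambda| .
\end{equation}
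Put $\tilde\omega=\omega(Y^*\cdot Y)$.

\begin{Lemma}\label{Energy}
Let $m=0$ and $\beta t^2\geq1$. For every link $\ell=xy$,
\[
\omega(\Delta_\ell)+\tilde\omega(\Delta_\ell)\leq Ct^2,\qquad
-\tilde\omega(S_x\cdot S_y)\geq\frac{MN^2}4-Ct-\frac C{\beta t^2}.
\]
\end{Lemma}
\begin{proof}
Use convexity of $\log Z(\beta)$, together with $Z(\beta)\geq e^{-\beta E_0}$ and $Z(\beta/2)\leq Z(1)e^{-(\beta/2-1)E_0}$. This gives
\[
\omega(H)\leq\frac2\beta\log\frac{Z(\beta/2)}{Z(\beta)}\leq E_0+\frac{C|\Lambda|}\beta .
\]
By (\ref{crude}) and lattice symmetry, $\omega(\Delta_\ell)\leq Ct^2$. Now fill the first $M/2$ flavours on even sites, and the others on odd sites. In this vector $S_x\cdot S_y$ has expectation $-MN^2/4$. So (\ref{upper}) and Lemma~\ref{SW} yield
\[
\tfrac12\tilde\omega(\Delta_\ell)+J\tilde\omega(S_x\cdot S_y)\leq-JMN^2/4+Ct^3+C/\beta ,
\]
which implies the other two claims.
\end{proof}

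\section{Chiral long range order}\label{Order}

For operators $A_j$ of definite Fermi parity and times $\beta>\tau_1>\dots>\tau_k>0$, write
\[
\la A_1(\tau_1)\cdots A_k(\tau_k)\ra=Z^{-1}\Tr_G\big(e^{-(\beta-\tau_1)H}A_1e^{-(\tau_1-\tau_2)H}\cdots A_ke^{-\tau_kH}\big).
\]
Other orders are defined by time ordering, so the symbols $A(\tau)$ graded-commute. An {\em observable} will mean a sum of even monomials in these symbols, integrated over the times with bounded weights.

\subsection{The Hilbert space of a reflection plane.}

Reflection positivity for lattice gauge fields and for fermions with flux $\pi$ is well known \cite{OS,Li,JP}. We need an explicit form of the associated Hilbert space.

Let $\theta$ be the reflection in a pair of opposite planes which bisect links, and let $\Lambda_\pm$ be the two halves of $\Lambda$. The {\em cut links} are $(x,\theta x)$, with $x$ in the boundary $\partial$ of $\Lambda_+$. Define an antilinear multiplicative $*$-map $\Theta$ from the operators of $\Lambda_+$ to those of $\Lambda_-$ as follows. On links, it is induced by reflection and complex conjugation of wave functions. On quarks, $\Theta\psi_x=s_x\psi^*_{\theta x}$, with the signs $s_x$ of Lemma~\ref{Signs}. Then $\Theta S_x(\Gamma)=-S_{\theta x}(\Gamma)$ for Hermitian $\Gamma$. Moreover, $\Theta$ maps the gauge unitaries of $\Lambda_+$, and the terms of $H$ inside $\Lambda_+$, to their mirror images. We have
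\begin{equation}\label{split}
H=H_++\Theta H_++\sum_{\ell\ {\rm cut}}\Delta_\ell-\sum_e\lambda_e\,i^{|e|}\sum_{a,b}A_{e,a}\,\pi_e(U)_{ab}\,\Theta A_{e,b}.
\end{equation}
There are two kinds of index $e$.
\begin{itemize}
\item A {\em hop} has $|e|=1$ and $\lambda_e=t$. For each $x\in\partial$ and each flavour $\alpha$ there are two hops: $A_{e,a}=\psi^*_{xa\alpha}$ with $\pi_e(U)=U_{x\theta x}$, and $A_{e,a}=\psi_{xa\alpha}$ with $\pi_e(U)=\overline{U_{x\theta x}}$.
\item An oriented cut plaquette has $|e|=0$ and $\lambda_e=\kappa$. The $A_{e,a}$ are the entries of its side $U_{xy}$ in $\Lambda_+$, and $\pi_e(U)=\overline{U_{x\theta x}}\otimes U_{y\theta y}$.
\end{itemize}
An {\em event} is a pair $(e,\tau)$ with $0<\tau<\beta$. A {\em history} $\xi$ is a finite list of events. On histories we use the measure
\[
\int d\xi=\sum_n\frac1{n!}\prod_{j=1}^n\Big(\sum_{e_j}\lambda_{e_j}\int_0^\beta d\tau_j\Big).
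\]
Let $V_\xi$ be the tensor product of the colour spaces of the events. It carries the representation $\pi=\bigotimes\pi_{e_j}$ of $G^\partial$. An event contributes one factor $\mathbb C^N$ or $\overline{\mathbb C^N}$ for each cut link which it involves. Let $\cK$ be the Hilbert space of square integrable functions
\[
\xi\mapsto u(\xi)\in L^2(G^\partial)\otimes V_\xi
\]
which are graded-symmetric under reordering of the list, hops being odd. We write $(\cdot,\cdot)$ for its inner product.

Consider one cut link, and let $\lambda$ and $r$ be the left and right regular representations on its copy of $L^2(G)$. Let $\rho_\tau$ be the representation of $G$ which acts by $r$ and, simultaneously, on the colour factors of that link belonging to events before time $\tau$. Let $\Delta_\xi(\tau)$ be its Casimir operator. It commutes with $\lambda$ and with $\rho_{\tau'}$ for $\tau'\geq\tau$. Hence {\em all the $\Delta_\xi(\tau)$ commute with each other}, and with the orthogonal projection
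\[
\Pi=\int_G\lambda(U)\rho_\beta(U)\,dU .
\]
Put $R_\xi=\prod\Pi\exp\big(-\frac12\int_0^\beta\Delta_\xi(\tau)\,d\tau\big)$, the product being over the cut links.

Let $F$ be an observable of $\Lambda_+$. Define $\Phi_F(\xi,\zeta)\in V_\xi$, for $\zeta\in G^\partial$, as follows. Form the time ordered product of $A_{e_1,a_1}(\tau_1)\cdots A_{e_n,a_n}(\tau_n)F$ with the evolution $H_+$. Multiply on the left by the gauge unitary of $\Lambda_+$, take the trace over the Hilbert space of $\Lambda_+$, and integrate over the $\zeta_x$ with $x\notin\partial$. Set
\[
\hat\Phi_F(\xi)(\zeta^{-1})=\pi(\zeta)\,\overline{\Phi_F(\xi,\zeta)},\qquad u_F(\xi)=Z^{-1/2}R_\xi\hat\Phi_F(\xi).
\]

\begin{Proposition}\label{RP}
For observables $F,F'$ of $\Lambda_+$ we have $\la F\,\Theta F'\ra=(u_F,u_{F'})$.

Suppose that on the left we also insert, at a time $\tau$ and on a cut link, an operator which is scalar on each isotypic component of $r$. Then on the right it becomes the operator with the same values on the isotypic components of $\rho_\tau$.
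\end{Proposition}
\begin{proof}
Expand in the last sum of (\ref{split}); this Dyson series converges absolutely. Terms with an odd number of hops have zero trace. For an even number $n$ of hops, moving all operators of $\Lambda_+$ to the left produces the factor $i^n(-1)^{n(n-1)/2}=1$. After writing $P_G=\int W_\zeta\,d\zeta$, each term is a product of $\Phi_F$, of $\overline{\Phi_{F'}}$, and of one matrix valued trace for each cut link.

We compute that trace for a link with gauge parameters $\zeta,\zeta'$ at its ends. Let $\mathsf U_\tau$ be multiplication by the tensor product of the link matrices of the events before $\tau$. Then $\mathsf U_\tau^*r\,\mathsf U_\tau=\rho_\tau$. So the alternating product of heat operators and link matrices equals $\mathsf U_\beta k$, where $k=\exp(-\int_0^\beta\Delta_\xi)$. Moreover
\[
\lambda(\zeta)r(\zeta')\,\mathsf U_\beta k=\pi(\zeta)^{-1}\,\mathsf U_\beta\lambda(\zeta)\,k\,r(\zeta')\,\pi(\zeta').
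\]
The integral kernel of $k$ is smooth and left invariant. The partial trace of $\mathsf U_\beta\lambda(\zeta)k\,r(\zeta')$ over $L^2(G)$ is therefore
\[
\int\pi(U)\,k(\zeta^{-1}U,U\zeta'^{-1})\,dU=\int\pi(U)\,k(U^{-1}\zeta^{-1}U,\zeta'^{-1})\,dU=(\Pi k)(\zeta^{-1},\zeta'^{-1}).
\]
Integration over the gauge parameters gives the first claim. An inserted operator is conjugated by $\mathsf U_\tau$ in the same way as the heat operators. It then has the same commutation properties as $\Delta_\xi(\tau)$, and can be included in $k$.
\end{proof}

\subsection{An infrared bound for quark bilinears.}

For the rest of Sect.~\ref{Order} let $m=0$ and $\beta t^2\geq1$. Fix $\delta_0\geq2$. In this section the constants may depend on $\delta_0$, and $t$ is small depending on $\delta_0$. Write $\beta=K\delta$, with $K\geq3$ an integer and $\delta_0\leq\delta\leq\delta_0+1$. Put $I_n=[n\delta,(n+1)\delta]$ for $0\leq n<K$.

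Let $\Gamma$ be $1$ or $\Gamma_0$. We replace $\varphi_x=(-1)^xM^{-1/2}S_x(\Gamma)$ by the observables
\[
B_{x,n}=\frac{(-1)^x}{D\sqrt M}\sum_{a,\alpha}\Gamma_{\alpha\alpha}\int_{I_n}\int_{I_n}e^{-|s-s'|}\,\psi^*_{xa\alpha}(s)\,\psi_{xa\alpha}(s')\,ds\,ds',
\]
where $D=\int_0^\delta\int_0^\delta e^{-|s-s'|}\,ds\,ds'\geq2(\delta-1)$. They satisfy $\Theta B_{x,n}=B_{\theta x,n}$.

\begin{Lemma}\label{Create}
For $j=(x,n)$ with $x\in\partial$, there are vectors $\Xi_j\in\cK$ such that
\begin{itemize}
\item[(i)] $\la FB_j\ra=(u_F,\Xi_j)$ for every observable $F$ of $\Lambda_+$,
\item[(ii)] $(\Xi_j,\Xi_{j'})=(u_{B_{j'}},u_{B_j})$ for $j\neq j'$,
\item[(iii)] $\displaystyle\|\Xi_j\|^2\leq\varrho:=\frac{1+C\sqrt t}{J(\delta-1)}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\ell=(x,\theta x)$. A {\em pair} $q=(\alpha,s,s')$ consists of the hop $\psi^*_{x\alpha}$ at time $s\in I_n$ and the hop $\psi_{x\alpha}$ at time $s'\in I_n$. Put
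\[
\int dq=\sum_\alpha\iint ds\,ds',\qquad f(q)=\frac{(-1)^x\Gamma_{\alpha\alpha}}{D\sqrt M}\,e^{-|s-s'|}.
\]
Write $\xi q$ for the history $\xi$ followed by $q$, and $\int_q$ for the integral over the time interval between $s$ and $s'$. Let $\iota_q:V_\xi\to V_{\xi q}$ be tensoring with the invariant vector $\sum_ae_a\otimes\bar e_a$, so that $\|\iota_q\|^2=N$. This map intertwines $\pi$ and $\Pi$. It also intertwines $\Delta_\xi(\tau)$ with $\Delta_{\xi q}(\tau)$, except on the link $\ell$ for $\tau$ between $s$ and $s'$. Using the Casimir operators of $\ell$, define
\[
a(\xi,q)=e^{-\frac12\int_q\Delta_\xi}\;\iota_q^*\;e^{\frac12\int_q\Delta_{\xi q}},\qquad\hbox{so that}\qquad a(\xi,q)R_{\xi q}=R_\xi\iota_q^* .
\]
These operators preserve the finite dimensional Peter--Weyl blocks of $L^2(G^\partial)$, and algebraic identities between them are meant block by block.

By definition, $\hat\Phi_{FB_j}(\xi)=\int dq\,f(q)\,\iota_q^*\hat\Phi_F(\xi q)$. Therefore
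\begin{equation}\label{annih}
u_{FB_j}(\xi)=\int dq\,f(q)\,a(\xi,q)\,u_F(\xi q).
\end{equation}
We define
\[
\Xi_j(\xi)=t^{-2}\sum_{q\subset\xi}f(q)\,a(\xi\setminus q,q)^*\,u_1(\xi\setminus q),
\]
where each term includes the sign of the reordering of $\xi$ into $(\xi\setminus q)q$. For $g$ independent of the ordering of $\xi$, the definition of $d\xi$ gives
\begin{equation}\label{Mecke}
\int d\xi\sum_{q\subset\xi}g(\xi\setminus q,q)=t^2\int d\xi\int dq\,g(\xi,q).
\end{equation}

We first prove (iii). The estimate will be made on the sum of the norms of the terms in $\Xi_j(\xi)$, so it also justifies the interchanges of integrals in (i) and (ii).

Let $k$ be the number of events of $\xi$ which involve $\ell$ during $I_n$, and let $\tau_0=n\delta$. These events cut the interval of $q$ into successive pieces, of lengths $l_1,l_2,\dots$. On the $i$-th piece let $\Delta_i$ and $\Delta_i'$ be the values of $\Delta_\xi(\tau)\otimes1$ and of $\Delta_{\xi q}(\tau)$. If $i\leq i'$, the tensor factors entering $\Delta_i$ are among those entering $\Delta'_{i'}$, so these two operators commute. We may thus move $\Delta_1$, then $\Delta_2$, and so on, to the left, and obtain
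\begin{equation}\label{ordered}
a(\xi,q)^*=e^{\frac12l_1(\Delta_1'-\Delta_1)}\,e^{\frac12l_2(\Delta_2'-\Delta_2)}\cdots\iota_q .
\end{equation}
Adding one defining or conjugate factor changes the square root of a Casimir operator by at most $1$, by the triangle inequality for the vector of generators. All operators in (\ref{ordered}) commute with $\Delta_\xi(\tau_0)$. On its eigenspace for the eigenvalue $y^2$, $y\geq0$, we have $\Delta_i\leq(y+k)^2$ and hence $\Delta'_i-\Delta_i\leq1+2(y+k)$. On that eigenspace,
\[
\|a(\xi,q)^*\|^2\leq Ne^{|s-s'|}\,e^{2\delta(y+k)} .
\]
The history $\xi q$ contains at most $e^k$ pairs, and $\int dq\,f(q)^2e^{|s-s'|}=1/D$. So the Schwarz inequality and (\ref{Mecke}) give
\begin{equation}\label{Xinorm}
\|\Xi_j\|^2\leq\frac N{t^2D}\,(u_1,\Upsilon u_1),\qquad
\Upsilon=\exp\Big((1+2\delta)k+2\delta\sqrt{\Delta_\xi(\tau_0)}\Big).
\end{equation}
The prefactor is at most $1/(J(\delta-1))$. It remains to show that $(u_1,\Upsilon u_1)\leq1+C\sqrt t$.

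In the unit vector $u_1$, the commuting operators $k$ and $\Delta_\xi(\tau)$ have a joint probability distribution. Let $V^\ell$ be the sum of the hopping and plaquette terms of $H$ containing $\ell$, so that $\|V^\ell\|\leq Ct$. By Proposition~\ref{RP} and H\"older's inequality, for $z\geq1$ and $b\geq0$,
\begin{equation}\label{moment}
\big(u_1,\,z^ke^{b\int_{I_n}\sqrt{\Delta_\xi}}\,u_1\big)=Z^{-1}\Tr_G\big(e^{-\delta H'}e^{-(\beta-\delta)H}\big)\leq\big(Z^{-1}\Tr_Ge^{-\beta H'}\big)^{1/K},
\end{equation}
where $H'=H+(z-1)V^\ell-b\sqrt{\Delta_\ell}$. Taking $z=2$ and $b=0$ shows that $k\neq0$ has probability at most $Ct$. The probability that $\Delta_\xi(\tau_0)\neq0$ is $\omega(1-P_\ell)\leq Ct^2$. So $\Upsilon=1$ except with probability $Ct$, and by the Schwarz inequality it suffices to bound the expectation of $\Upsilon^2$ by a constant.

For $\tau\in I_n$ we have $\sqrt{\Delta_\xi(\tau_0)}\leq\sqrt{\Delta_\xi(\tau)}+k$. So that expectation is at most (\ref{moment}) with $z=e^{2+8\delta}$ and $b=4$. Let $H^\ell=H-V^\ell-\Delta_\ell$, so that $H'\geq H^\ell+\frac12\Delta_\ell-C$. By Lemma~\ref{Pos}(i) for the lattice without $\ell$,
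\begin{align*}
\Tr_Ge^{-\beta(H^\ell+\Delta_\ell/2)}&=\int d\zeta\;\Tr_{\rm rest}\big(W_\zeta e^{-\beta H^\ell}\big)\Tr_\ell\big(W_\zeta e^{-\beta\Delta_\ell/2}\big)\\
&\leq C\int d\zeta\;\Tr_{\rm rest}\big(W_\zeta e^{-\beta H^\ell}\big)
=C\Tr_G\big(P_\ell e^{-\beta(H^\ell+\Delta_\ell)}\big)\leq Ce^{C\beta}Z .
\end{align*}
Thus (\ref{moment}) is bounded by a constant, and (iii) is proved.

Next, $\la FB_j\ra=(u_{FB_j},u_1)$, and (\ref{annih}) with (\ref{Mecke}) gives (i).

For (ii), let $q$ and $q'$ be pairs belonging to $j$ and $j'$. They lie on different links or in disjoint time intervals. So $\iota_{q'}$ intertwines the Casimir operators occurring in $\int_q$, and conversely. Also $\iota_q^*\iota_{q'}=\iota_{q'}\iota_q^*$, and $\xi qq'$ is an even reordering of $\xi q'q$. Hence
\[
a(\xi q',q)\,a(\xi q,q')^*=a(\xi,q')^*\,a(\xi,q).
\]
Applying (\ref{Mecke}) twice, we get
\begin{align*}
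(\Xi_j,\Xi_{j'})&=\int d\xi\,dq\,dq'\,f(q)f(q')\,\big(a(\xi q',q)^*u_1(\xi q'),\;a(\xi q,q')^*u_1(\xi q)\big)\\
&=\int d\xi\,dq\,dq'\,f(q)f(q')\,\big(a(\xi,q')u_1(\xi q'),\;a(\xi,q)u_1(\xi q)\big).
\end{align*}
By (\ref{annih}) this is $(u_{B_{j'}},u_{B_j})$.
\end{proof}

For a function $c$ on $\Lambda$ let $\hat c(p)=\sum_xe^{-ipx}c(x)$. Write $\int_p=|\Lambda|^{-1}\sum_p$ for the average over the dual lattice, and put $\gamma_p=\frac13\sum_j\cos p_j$.

\begin{Proposition}\label{IR}
Let $\chi(x-y)=K^{-1}\sum_{n,n'}\re\la B_{x,n}B_{y,n'}\ra$. Then
\[
\hat\chi(p)\leq\frac\varrho{6(1-\gamma_p)}\qquad\hbox{for }p\neq0 .
\]
\end{Proposition}
\begin{proof}
For a real function $h$ on $\Lambda$ put
\[
B(h)=\sum_n\sum_{xy}(h_x-h_y)(B_{x,n}-B_{y,n}),\qquad
Q(h)=\re\la B(h)^2\ra-K\varrho\sum_{xy}(h_x-h_y)^2 .
\]
Given a reflection, write $B(h)=F+\Theta F'+X-\Theta X$. Here $F$ and $\Theta F'$ come from the links inside $\Lambda_+$ and $\Lambda_-$, and
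\[
X=\sum_{x\in\partial}\sum_n(h_x-h_{\theta x})B_{x,n}.
\]
Let $\Xi$ be the same linear combination of the $\Xi_{x,n}$, and let $w=\Xi-u_X$. Proposition~\ref{RP} and Lemma~\ref{Create}(i) give, with real parts understood throughout,
\begin{align*}
\la B(h)^2\ra&=\la F^2\ra+\la F'^2\ra+2(u_F,u_{F'})+2(u_F-u_{F'},w)+2(u_X,w)\\
&=\tfrac12\la(F+\Theta F)^2\ra+\tfrac12\la(F'+\Theta F')^2\ra-\|u_F-u_{F'}-w\|^2+\|\Xi\|^2-\|u_X\|^2 .
\end{align*}
By Lemma~\ref{Create}(ii), the off-diagonal terms of $\|\Xi\|^2-\|u_X\|^2$ cancel. By (iii), the rest is at most $K\varrho\sum_{x\in\partial}(h_x-h_{\theta x})^2$. Hence
\[
Q(h)\leq\tfrac12Q(h^+)+\tfrac12Q(h^-),
\]
where $h^\pm$ is the $\theta$-symmetric function which agrees with $h$ on $\Lambda_\pm$.

We conclude by the usual maximum principle. Among the functions with values in a given finite set, choose a maximizer of $Q$ with the fewest links on which $h_x\neq h_y$. If there were such a link, reflection through it would give two maximizers, one of them with fewer such links. So the maximizer is constant, and $Q\leq0$. Now take $h_x=\cos px$ and $h_x=\sin px$.
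\end{proof}

\subsection{The sum rule.}

We must return from $B_{x,n}$ to operators at a sharp time. Let $\tilde\varphi_x=Y^*\varphi_xY$ and $\tilde\varphi_p=|\Lambda|^{-1/2}\sum_xe^{-ipx}\tilde\varphi_x$. Put
\[
s(p)=\omega(\tilde\varphi_p^*\tilde\varphi_p),\qquad d(p)=\omega\big([\tilde\varphi_p^*,[H,\tilde\varphi_p]]\big).
\]
Both are nonnegative, and $\int_ps(p)\leq C$. The next lemma replaces the Falk--Bruch inequality used in \cite{DLS}.

\begin{Lemma}\label{FB}
There are functions $\tilde s$ and $\hat c$ with $\int_p|\tilde s-s|\leq Ct$ and $\int_p|\hat c|\leq C$, such that for $p\neq0$
\[
|\tilde s(p)|^2\leq\Big(\frac\varrho{6(1-\gamma_p)}+|\hat c(p)|\Big)\Big(\frac{\delta\,d(p)}4+\frac{s(p)}{K-1}\Big).
\]
\end{Lemma}
\begin{proof}
We work on $\cH_G$. Let $T=e^{-\delta H}$, and let $X_x$ be the evolution over $I_0$ with $B_{x,0}$ inserted. It is gauge invariant, and it is selfadjoint because the weight $e^{-|s-s'|}$ is invariant under time reversal.

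Commute the two quark operators in $X_x$ to time $0$. The two time orders have equal weight, and $\frac12(\psi^*\psi-\psi\psi^*)=\psi^*\psi-\frac12$. So the main term is $T\varphi_x$. Each remainder contains a commutator of $H$ with a quark operator, of norm at most $Ct$. By (\ref{Holder}),
\begin{equation}\label{close}
\|X_x-T\tilde\varphi_x\|_K\leq CtZ^{1/K}.
\end{equation}
Define $X_p$ in the same way as $\tilde\varphi_p$, and put
\[
\tilde s(p)=\frac1{2Z}\Tr_G\big[X_p^*(\tilde\varphi_pT^{K-1}+T^{K-1}\tilde\varphi_p)\big].
\]
The Schwarz inequality, Plancherel's formula and (\ref{close}) give
\[
\int_p|\tilde s-s|\leq Z^{-1}\big\|T^{K/2-1}(X_x-T\tilde\varphi_x)\big\|_2\,\big\|\tilde\varphi_xT^{K/2}\big\|_2\leq Ct .
\]

Let $c(x-y)=\re\la B_{x,0}B_{y,0}\ra$. This function is even, it is bounded by (\ref{Holder}), and it is reflection positive by Proposition~\ref{RP}. So $\int_p|\hat c|\leq C$ by Lemma~\ref{Fourier}. Choose an eigenbasis of $H$ with energies $E_i$, and let $y_i=e^{-\delta E_i}$. The terms of $\chi$ with $n\neq n'$ give
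\[
\hat\chi(p)-\hat c(p)=Z^{-1}\sum_{i,j}|(X_p)_{ij}|^2k_{ij},\qquad k_{ij}=\sum_{n=0}^{K-2}y_i^ny_j^{K-2-n}.
\]
Since $k_{ij}\geq(K-1)(y_iy_j)^{K/2-1}$, we have
\begin{align*}
\frac{(y_i^{K-1}+y_j^{K-1})^2}{k_{ij}}&=(y_i-y_j)(y_i^{K-1}-y_j^{K-1})+\frac{4(y_iy_j)^{K-1}}{k_{ij}}\\
&\leq\delta(E_j-E_i)(y_i^K-y_j^K)+\frac{2(y_i^K+y_j^K)}{K-1}.
\end{align*}
The sum of the last line against $Z^{-1}|(\tilde\varphi_p)_{ij}|^2$ is $\delta d(p)+4s(p)/(K-1)$. Apply the Schwarz inequality with weights $k_{ij}$ to $\tilde s(p)$, and use Proposition~\ref{IR}.
\end{proof}

Define
\begin{equation}\label{sigma}
I=\int_{[-\pi,\pi]^3}(\gamma_p)_+\sqrt{\frac{1+\gamma_p}{1-\gamma_p}}\,\frac{d^3p}{(2\pi)^3},\qquad
\sigma_0^2=\frac{N^2-2I^2(M^2-1)}8 .
\end{equation}
Call $(N,M)$ {\em admissible} if $\sigma_0^2>0$, and then take $\sigma_0>0$. The integral $I$ is that of \cite{KLS}, with numerical value $0.3499$ (cf.\ the table in \cite{BU}). So $2I^2<\frac14$, and every even $M\leq2N$ is admissible.

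For $N=3$ and $M=4$ no numerical integration is needed. Let $W<1.517$ be Watson's integral, the mean of $(1-\gamma_p)^{-1}$. The symmetry $\gamma_p\to-\gamma_p$ and the Schwarz inequality give $I\leq\frac12\sqrt{W-1}\,(1+6^{-1/2})<0.51$, and $30\cdot0.51^2<9$.

\begin{Theorem}\label{LRO}
Let $(N,M)$ be admissible and $m=0$. There are $t_0,\beta_0,L_0>0$ such that
\[
\omega(\cO^2)\geq\sigma_0^2\,|\Lambda|^2
\]
whenever $0<t\leq t_0$, $\beta_0/t^2\leq\beta\leq\infty$ and $L\geq L_0$.
\end{Theorem}
\begin{proof}
It suffices to treat finite $\beta$. For $\Gamma\in\{1,\Gamma_0\}$ and a link $xy$, put
\[
w_\Gamma=\tilde\omega(\varphi_x\varphi_y)=\int_p\gamma_p\,s(p),\qquad
l_\Gamma=|\Lambda|^{-2}\,\omega\Big(\big({\textstyle\sum_x}\varphi_x\big)^2\Big).
\]
By $U(M)$ invariance, $-\tilde\omega(S_x\cdot S_y)=w_1+(M^2-1)w_{\Gamma_0}$.

By Lemmas~\ref{SW} and \ref{Energy}, we may compute $d(p)$ from $H_{\rm eff}$, $\varphi_x$ and $\tilde\omega$, with an error at most $Ct^3$. Since $n_x$ commutes with $H_{\rm eff}$, we get $d(p)\leq Ct^3$ for $\Gamma=1$. For $\Gamma=\Gamma_0$ we average over the traceless $T^r$. We use that $S_x(T^r)+S_y(T^r)$ commutes with $S_x\cdot S_y$, and that $\sum_r[T^r,[T^r,T']]=2MT'$ for traceless $T'$. A link in direction $j$ then contributes $2MJw_{\Gamma_0}|1+e^{ip_j}|^2/|\Lambda|$. So
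\[
d(p)\leq12MJw_{\Gamma_0}(1+\gamma_p)+Ct^3\qquad\hbox{for }\Gamma=\Gamma_0 .
\]

As $s\geq0$ and $s(0)/|\Lambda|\leq l_\Gamma+Ct$, we have
\[
w_\Gamma\leq l_\Gamma+Ct+\int_{p\neq0}(\gamma_p)_+|\tilde s(p)| .
\]
Insert Lemma~\ref{FB}, and split the square root of each of its two factors into the sum of the square roots. In three dimensions $\int_{p\neq0}(1-\gamma_p)^{-1}\leq C$. Also $\varrho\leq C/t^2$. By the Schwarz inequality, all terms but the main one are then bounded by $\varepsilon=C\sqrt t+C(\beta t^2)^{-1/2}$. We obtain
\[
w_1\leq l_1+\varepsilon,\qquad w_{\Gamma_0}\leq l_{\Gamma_0}+I'\sqrt{M(w_{\Gamma_0})_+/2}+\varepsilon .
\]
Here $I'=I_L\sqrt{\delta/(\delta-1)}$, and $I_L\to I$ is the Riemann sum of (\ref{sigma}) over $p\neq0$. The second inequality implies $w_{\Gamma_0}\leq2l_{\Gamma_0}+MI'^2/2+2\varepsilon$. By Lemma~\ref{Pos}(iv), $l_1\leq l_{\Gamma_0}$. Lemma~\ref{Energy} now gives
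\[
\frac{MN^2}4\leq(2M^2-1)\,l_{\Gamma_0}+\frac{M(M^2-1)}2I'^2+C\varepsilon ,
\]
that is,
\[
\frac{\omega(\cO^2)}{|\Lambda|^2}=Ml_{\Gamma_0}\geq\frac{M^2}{4(2M^2-1)}\big(N^2-2I'^2(M^2-1)\big)-C\varepsilon .
\]
The prefactor is strictly larger than $1/8$. Choose first $\delta_0$ and $L_0$ large, and then $t_0$ small and $\beta_0$ large.
\end{proof}

\section{The baryon gap}\label{Baryon}

In this section $M$ is any even number and $0\leq m\leq t^3$. A nonzero baryon number will force a line of defects to wind around the imaginary time circle, and we show that such lines are rare. Winding arguments for charge gaps were used in \cite{ALSSY}, and recently for the Hubbard model in \cite{Mott}. Our Hamiltonian has no on-site term which penalizes a baryon. The energy of a defect comes from the exchange interaction $J$, on the same scale as the gapless modes.

\subsection{Dressed quark numbers.}

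Let $q_{xy}=-q_{yx}$ be the operator on the link $xy$ which is $1$ on the span of the entries of $U_{xy}$, is $-1$ on the span of their conjugates, and is $0$ on the orthogonal complement. The two spans are orthogonal since $N\geq3$. Put
\[
\nu_x=n_x-\sum_{y\sim x}q_{xy}.
\]
These are bounded, integer valued, gauge invariant operators, with $\sum_x\nu_x=\cN$. They commute with each other and with $H_0+m\cO$.

Let $V$ be a single hopping or plaquette term, and let $P$ project onto zero flux on its links. Starting from zero flux, a hop changes $n_x$ and $\sum_yq_{xy}$ by the same amount, and a plaquette changes neither. Hence
\begin{equation}\label{conserve}
VP\ \hbox{ and }\ PV\ \hbox{ commute with every }\nu_x .
\end{equation}

\begin{Lemma}\label{Peierls}
$\displaystyle H\geq E_0+ct^2\sum_{xy}(\nu_x+\nu_y)^2-Ct^3|\Lambda|$.
\end{Lemma}
\begin{proof}
Let $H'=H_{\rm eff}-\frac J{2M}\sum_{xy}(n_x+n_y)^2$. This commutes with all $n_x$. Let $e(n)$ be its lowest eigenvalue for given values $n=(n_x)$. The products $n_xn_y$ cancel in $H'$, so its coupling across a reflection plane is
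\[
-J\sum_{x\in\partial}\sum_{r\geq1}S_x(T^r)\,\Theta S_x(T^r).
\]
Expand the trace of $e^{-\beta H'}$ over the sector $n$ in this coupling, apply the Schwarz inequality, and let $\beta\to\infty$. This gives $2e(n)\geq e(n^+)+e(n^-)$, where $n^\pm$ agrees with $n$ on $\Lambda_\pm$ and $n^\pm_{\theta x}=-n^\pm_x$. By the maximum principle used in Proposition~\ref{IR}, some minimizer of $e$ has $n_x+n_y=0$ on every link. In that sector $H'=H_{\rm eff}$. Hence $H'\geq E_{\rm eff}$.

With Lemma~\ref{SW} and (\ref{upper}) we get
\[
YHY^*\geq E_0+\tfrac12H_0+\frac J{2M}\sum_{xy}(n_x+n_y)^2-Ct^3|\Lambda| .
\]
Replacing $n$ by $\nu$ changes the right side by at most $Ct^2H_0$. Conjugation by $Y^*$ changes each $(\nu_x+\nu_y)^2$ by at most $Ct$ in norm.
\end{proof}

\subsection{A Peierls argument in space and time.}

Expand $Z^{-1}\Tr_Ge^{-\beta H}$ in the hopping and plaquette terms, and insert the joint spectral resolution of the $\nu_x$ between them. This defines a complex measure $\E$, of total mass one, on piecewise constant periodic paths $\tau\mapsto\nu(\tau)$. The number of jumps has all exponential moments with respect to its total variation. Each jump affects only sites of one link or plaquette, and preserves $\sum_x\nu_x$.

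This measure is reflection positive in all four directions. For a time reflection, the expectation of a functional times its reflected conjugate has the form $Z^{-1}\Tr_G(A^*A)$.

A spatial reflection acts by $\nu_x\mapsto-\nu_{\theta x}$. For $x\in\Lambda_+$ write $\nu_x=\nu_x^+-q_{x\theta x}$, where the last term is absent if $x\notin\partial$. Then $\nu_x^+$ is an operator of $\Lambda_+$, and $-\nu_{\theta x}=\Theta\nu^+_x-q_{x\theta x}$. In the expansion of Proposition~\ref{RP}, fix the history and also the paths of the $q_{x\theta x}$. By the second part of that proposition, fixing these paths inserts an orthogonal projection. A functional of $\nu$ on $\Lambda_+$ and its reflected conjugate are then insertions in the two halves, related by $\Theta$. So each term is a squared norm.

Let $\beta=K\tau_*$ with $K$ even. Divide space-time into {\em blocks}, each a $2\times2\times2$ cube of sites times an interval of length $\tau_*$. There is an even number of blocks in each direction; let $n_*=K|\Lambda|/8$ be their total number. For a functional $F$ of one block, let $\|F\|$ be the $n_*$-th root of the expectation of the product of all its reflected copies. The chessboard estimate \cite[Sect.~4]{FILS} states that
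\begin{equation}\label{chess}
\Big|\E\prod_bF_b\Big|\leq\prod_b\|F_b\|
\end{equation}
if $F_b$ depends only on the block $b$. Its proof uses only the reflection symmetries and their Schwarz inequalities, so it applies to $\E$. By expanding the product of reflected copies, (\ref{chess}) also shows that $\|\cdot\|$ obeys the triangle inequality for sums and integrals (cf.\ \cite{Bi}).

Let $\nu_b$ be the sum of the $\nu_x$ over the cube of $b$. Call $b$ {\em good} if, during its time interval, these $\nu_x$ are constant and $\nu_b=0$. Otherwise call it {\em bad}.

\begin{Lemma}\label{Bad}
For every $\varepsilon>0$ there are $A,t_1>0$ with the following property. If $t\leq t_1$, $\tau_*=A/t^2$ and $|\mu|\leq1/\tau_*$, then for every $\Lambda$
\[
\limsup_{K\to\infty}\big\|1_{\{b\ {\rm bad}\}}\,e^{\mu\int\nu_b}\big\|<\varepsilon ,
\]
where the integral is over the time interval of $b$.
\end{Lemma}
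\begin{proof}
Let $k$ be the number of jumps in $b$, and put $F_z=z^ke^{\mu\int\nu_b}$. Let $|z|=R\geq2$. The expectation of the product of all reflected copies of $F_z$ is $Z^{-1}\Tr_G$ of a product of $K$ operators $e^{-\tau_*H_z}$. Each $H_z$ is obtained from $H$ in two steps. We add terms $\pm\mu\nu_b$. We also multiply each component of a term $V$ which changes $\nu$ by at most four factors $z$ or $\bar z$.

By (\ref{conserve}), these components are annihilated on both sides by $P$. So (\ref{crude}) gives, for small $t$,
\[
\re H_z\geq H-CR^4tH_0-C|\mu||\Lambda|\geq E_0-C(R^4t^3+|\mu|)|\Lambda| .
\]
Estimate one factor $e^{-\tau_*H_z}$ in trace norm and the others in operator norm, and use $Z\geq e^{-\beta E_0}$. If $AR^4t\leq1$, it follows that $\|F_z\|\leq C$ for all large $K$, uniformly on $|z|=R$. The constant is independent of $A$ and $R$. Cauchy's formula gives
\[
\|F_1-F_0\|=\Big\|\frac1{2\pi i}\oint_{|z|=R}\frac{F_z\,dz}{z(z-1)}\Big\|\leq\frac C{R-1}.
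\]
This is the contribution of the paths with a jump in $b$.

On the other bad paths, $\nu$ has on the cube one of boundedly many constant values with $\nu_b\neq0$. The reflected copies of such a value prescribe all $\nu_x$ at all times. Their expectation is computed from the compression of $H$ to that joint eigenspace. Each cube is a union of four disjoint links, so it contains a link with $\nu_x+\nu_y\neq0$. By Lemma~\ref{Peierls}, the compression is at least $E_0+ct^2|\Lambda|$ for small $t$. These paths therefore contribute at most $Ce^{-cA}$. Choose $R$ and $A$ large, and then $t_1$ small.
\end{proof}

\begin{Theorem}\label{Gap}
Let $N\geq3$ and let $M$ be even. There are $c,t_0>0$ such that for $0<t\leq t_0$, $0\leq m\leq t^3$ and every $\Lambda$,
\[
H-E_0\geq ct^2\,|\cN|\qquad\hbox{on }\cH_G .
\]
\end{Theorem}
\begin{proof}
Call two blocks adjacent if they touch, possibly only at a corner. A block has at most $80$ neighbours. A {\em cluster} is a connected component of the set of bad blocks. Its charge at time $\tau$ is the sum of $\nu_b(\tau)$ over its blocks at that time.

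This charge is constant in time. Indeed, the blocks affected by a jump are bad and mutually adjacent, so they lie in one cluster, and the jump preserves their total charge. At the boundary between two time layers, a cube with $\nu_b\neq0$ is bad in both layers. A cluster with fewer than $K$ blocks misses a layer, and so has charge zero. Therefore
\[
e^{\beta\mu\cN}=\prod_\cC\big(1+(e^{\mu\int_\cC\nu}-1)\big),\qquad \int_\cC\nu=\sum_{b\in\cC}\int\nu_b ,
\]
where the product is over the clusters with at least $K$ blocks.

Expand the product and take expectations. We get a sum over families of disjoint, mutually non-adjacent connected sets $\cC$. The condition that these sets are clusters says that their blocks are bad and their neighbours are good. Each term is thus a sum of products of block functionals, with two choices for each $\cC$.

Apply (\ref{chess}), with Lemma~\ref{Bad} for $\pm\mu$ and for $0$. Note that $\|1_{\rm good}\|\leq1+\varepsilon\leq2$. For large $K$, each term is at most $\prod_\cC2(2^{80}\varepsilon)^{|\cC|}$ in modulus. There are at most $(80e)^n$ connected sets of $n$ blocks containing a given block. Fix $\varepsilon$ with $80e\,2^{80}\varepsilon\leq\frac12$. Then
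\[
Z^{-1}\Tr_Ge^{-\beta(H-\mu\cN)}=\E\,e^{\beta\mu\cN}\leq\exp\big(4n_*2^{-K}\big).
\]
Let $K\to\infty$ with $\Lambda$ fixed. The right side tends to $1$, so $H-\mu\cN\geq E_0$ on $\cH_G$. Take $\mu=\pm t^2/A$.
\end{proof}

\section{Ground states on the infinite lattice}\label{Infinite}

We recall the setting of \cite{GR}. For a finite connected sublattice $S$, the local algebra $\mathfrak A_S$ is the tensor product of its fermion algebra with the compact operators on its links. Let $\mathcal B_S$ be the same product with all bounded operators on the links, and let $\mathcal A_{\max}$ be the inductive limit of the $\mathcal B_S$. By \cite[Theorem~3.2]{GR}, the local time evolutions converge pointwise in norm, uniformly for bounded times, to an automorphism group $\alpha$ of $\mathcal A_{\max}$. The field algebra $\mathfrak A$ is generated by the orbits of the $\mathfrak A_S$. A state is {\em regular} if its GNS representation is nondegenerate on every $\mathfrak A_S$.

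Let $\omega_{L,m}$ be the normalized trace on the lowest eigenspace of $H$ in $\cH_G$. Identify $\Lambda$ with a cube about the origin, with the reversed signs $\eta$ at its boundary. By (\ref{crude}) and lattice symmetry,
\begin{equation}\label{flux}
\omega_{L,m}(\Delta_\ell)\leq Ct^2,\qquad|\omega_{L,m}(v_\ell)|\leq Ct ,
\end{equation}
where the second bound follows from the first since $P_\ell v_\ell P_\ell=0$. As $\Delta_\ell$ has compact resolvent, the restrictions of these states to each $\mathcal B_S$ form a relatively norm compact set.

For $0<m\leq t^3$, let $\omega_m$ be any limit of $\omega_{L,m}$ along a sequence $L\to\infty$. Let $\omega_0$ be any limit of such states along a sequence $m\downarrow0$. These are states on $\mathcal A_{\max}$ which are normal on every $\mathcal B_S$. They are invariant under $U(M/2)\times U(M/2)$ and under translations by $2\Z^3$.

Let $\Omega$ be the GNS vector of $\omega_m$. The {\em pion channel} is the closed span of the time translates of the vectors $S_x(\Gamma)\Omega$, where $\Gamma$ anticommutes with $\Gamma_0$. These matrices are the $M^2/2$ generators broken by the mass term. For Dirac fields they include the one giving $i\bar\Psi\gamma_5\Psi$. Momenta are defined modulo $\pi\Z^3$.

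\begin{Theorem}\label{Main}
Let $(N,M)$ be admissible, for example $N=3$ and $M=4$. There are $t_0,c,C>0$ such that the following hold for $0<t\leq t_0$ and $0\leq m\leq t^3$.
\begin{itemize}
\item[(i)] $\omega_m$ is a ground state for $\alpha$, and its restriction to $\mathfrak A$ is regular. It satisfies the Gauss law: $\omega_m(W_\zeta)=1$ for all $\zeta$ of finite support.
\item[(ii)] The chiral condensate satisfies $-\omega_m\big((-1)^xS_x(\Gamma_0)\big)\geq\sigma_0$ for all $x$. For $m=0$, the chiral transforms of $\omega_0$ form a family of distinct regular ground states of $\mathfrak A$, parametrized by $U(M)/(U(M/2)\times U(M/2))$.
\item[(iii)] Let $\epsilon(p)$ be the infimum of the energies $E$ for which $(E,p)$ or $(E,-p)$ lies in the energy--momentum spectrum of the pion channel. Then
\[
\epsilon(p)^2\leq Ct^2\big(t^2|p|^2+m\big).
\]
In particular, this channel has no gap for $m=0$.
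\item[(iv)] If $A\in\mathcal B_S$ is gauge invariant and changes the baryon number by $B$, then the energy spectrum of $A\Omega$ lies in $[ct^2|B|,\infty)$.
\end{itemize}
\end{Theorem}
\begin{proof}
We begin with (i) and (iv). Regularity follows from local normality, and the Gauss law passes to the limit.

Let $A$ be local. The Lieb--Robinson estimate in the proof of \cite[Theorem~3.2]{GR} compares the evolution of $A$ in a cube of radius $n$ with its evolution in a larger system. Of the larger system it uses only the norms of the interaction terms meeting the cube. So it applies also to a torus containing the cube, and it is uniform in the on-site parameter $m$. The difference tends to zero as $n\to\infty$, uniformly for bounded times. In a fixed cube the evolution is norm continuous in $m$.

It follows that the time correlation functions of local operators converge, uniformly for bounded times, along the sequences which define $\omega_m$. Thus $\omega_m$ is $\alpha$-invariant, and its GNS unitary group is strongly continuous. The spectral measure of $A\Omega$ is a weak limit of the finite volume spectral measures. These are supported in $[0,\infty)$ by Lemma~\ref{Pos}(ii), which proves (i). By Theorem~\ref{Gap}, the finite volume ground states have $\cN=0$, and in case (iv) the measures are supported in $[ct^2|B|,\infty)$.

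For (ii) we use the variational argument of \cite{KHL}. Let $\rho$ be the density matrix of $\omega_{L,0}$, and put $s=\omega_{L,0}(\cO^2)^{1/2}$. By Theorem~\ref{LRO}, $s\geq\sigma_0|\Lambda|$ for large $L$. The odd moments of $\cO$ in $\rho$ vanish by chiral symmetry. So
\[
\rho'=\tfrac12(1-\cO/s)\,\rho\,(1-\cO/s)
\]
is a density matrix in which $\cO$ has expectation $-s$. Write $E_0(m)$ for the ground energy at mass $m$. For $m=0$, the energy of $\rho'$ exceeds $E_0(0)$ by
\[
\frac{\omega_{L,0}\big([\cO,[H,\cO]]\big)}{4s^2}\leq\frac C{|\Lambda|}.
\]
Hence
\[
E_0(0)+m\,\omega_{L,m}(\cO)\leq E_0(m)\leq E_0(0)-ms+C/|\Lambda| .
\]
Divide by $m|\Lambda|$, use lattice symmetry, and let $L\to\infty$ and then $m\downarrow0$. This bounds the condensate.

Chiral rotations preserve the local algebras, and for $m=0$ they commute with $\alpha$. By invariance, $\omega_0(S_x(\Gamma))=a_x\tr\Gamma+b_x\tr(\Gamma_0\Gamma)$, and we have shown that $b_x\neq0$. So the stabilizer of $\omega_0$ is exactly $U(M/2)\times U(M/2)$. A locally normal state is determined by its restrictions to the $\mathfrak A_S$, so distinct transforms remain distinct on $\mathfrak A$.

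For (iii) we use a double commutator argument of the kind familiar for antiferromagnets (cf.\ \cite{Wa,GK2}). Choose a Hermitian $\Gamma$ with $\Gamma^2=1$ which anticommutes with $\Gamma_0$. For a real summable function $f$ with $\sum f_x^2=1$, put
\[
Q=\sum_xf_xS_x(\Gamma),\qquad Q'=\sum_x(-1)^xf_xS_x(i\Gamma_0\Gamma).
\]
Since $[\Gamma,i\Gamma_0\Gamma]=-2i\Gamma_0$, part (ii) gives
\begin{equation}\label{comm}
\sigma_0\leq\tfrac12|\omega_m([Q,Q'])|\leq\|Q\Omega\|\,\|Q'\Omega\| .
\end{equation}
We have $[Q,[v_{xy},Q]]=-(f_x-f_y)^2v_{xy}$, and likewise for $Q'$ with $f_x+f_y$ in place of $f_x-f_y$. Both operators commute with the gluon terms. Let $H_\omega$ be the GNS Hamiltonian. Then (\ref{flux}) gives
\[
\|H_\omega^{1/2}Q\Omega\|^2\leq C\Big(t^2\sum_{xy}(f_x-f_y)^2+m\Big),\qquad\|H_\omega^{1/2}Q'\Omega\|^2\leq Ct^2 .
\]
Indeed, these bounds hold in finite volume for $f$ of finite support, and they pass to the limits by lower semicontinuity.

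Suppose that $0<E<\epsilon(p)$. Take $\hat f$ smooth and supported close to $\pm p$. The spectrum is closed, so $Q\Omega$ and $Q'\Omega$ then have no spectrum below $E$. Shrinking the support of $\hat f$, we obtain from (\ref{comm}) that $\sigma_0^2E^2\leq Ct^2(t^2|p|^2+m)$.
\end{proof}

The statements in the Introduction follow on multiplying all energies by $e_0$, since $e_0t^2=1/(2C_Fg^2a)$.

\section{Conclusions.}

For massless quarks at strong coupling, the ground state of the lattice QCD Hamiltonian (\ref{QCD}) with $N=3$ and $N_f=1$ is not unique. There is a continuous family of regular ground states which satisfy the Gauss law, and each has a chiral condensate, a gapless pion channel and massive baryons. The following questions remain open.
\begin{itemize}
\item[(1)] For three colours, admissibility allows $M=2,4,6$. Two naive Dirac fields would require $M=8$, for which the sum rule used here is too weak.
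\item[(2)] We have not shown that our ground states are pure, nor that they exhaust the periodic ground states.
\item[(3)] Our bound on the pion energy is one-sided, and we have not constructed one-particle states.
\item[(4)] The arguments require large $g$, whereas the continuum limit is expected at $g\to0$.
\end{itemize}

\section{Appendix}

\begin{Lemma}\label{Signs}
For each reflection $\theta$ there are signs $s_x$, $x\in\Lambda_+$, such that $\eta_{\theta x\,\theta y}=-s_xs_y\eta_{xy}$ for all links $xy$ in $\Lambda_+$, and $s_x\eta_{x\theta x}=-1$ for all $x\in\partial$.
\end{Lemma}
\begin{proof}
The sign $-\eta_{xy}\eta_{\theta x\,\theta y}$ is symmetric in $x$ and $y$. Its product around any loop in $\Lambda_+$ is $1$, because loops have even length and $\theta$ preserves the loop products of $\eta$. So it equals $s_xs_y$ for suitable signs $s_x$.

Join $x,y\in\partial$ by a path in $\Lambda_+$, and close it with its mirror image and two cut links. The product of $\eta$ around this loop is $-s_x\eta_{x\theta x}\,s_y\eta_{y\theta y}$. If $x$ and $y$ are neighbours, we can take the loop to be a plaquette. If they face each other on the two boundary layers, we can take a straight winding loop. In both cases the product is $-1$. So $s_x\eta_{x\theta x}$ is constant on $\partial$, and we fix the overall sign of $s$.
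\end{proof}

\begin{Lemma}\label{Fourier}
Let $c$ be a real even function on $\Lambda$. Suppose that the matrix $\big(c(x-\theta y)\big)_{x,y\in\Lambda_+}$ is positive semidefinite for every reflection $\theta$. Then
\[
\int_p|\hat c(p)|\leq|c(0)|+6\sum_{j=1}^3c(e_j).
\]
\end{Lemma}
\begin{proof}
For a real sequence $s=(s_1,\dots,s_{L-1})$, consider the function on $\Z/L\Z$ which is $\frac12(s_n+s_{L-n})$ for $n\neq0$ and vanishes at $0$. Let $|s|_*$ be the mean modulus of its Fourier transform. We claim that
\begin{equation}\label{Hankel}
|s|_*\leq3(s_1+s_{L-1})
\end{equation}
if the Hankel matrix $(s_{i+j-1})_{i,j=1}^{L/2}$ is positive semidefinite.

A positive definite Hankel matrix is the moment matrix of a positive measure on $\mathbb R$, and a semidefinite one is a limit of such matrices. So it suffices to treat $s_n=y^{n-1}$ with $y$ real. By reversing and rescaling the sequence we may assume $|y|\leq1$. Clearly $|s|_*\leq1/(1-|y|)$. For $|y|<1$, the function $y^n+y^{L-n}$, $0\leq n<L$, is a positive multiple of the periodization of $y^{|n|}$. So its Fourier transform is nonnegative, with mean $1+y^L\leq2$. By continuity this holds also for $|y|=1$. Removing the value at $0$ gives $|s|_*\leq2/|y|$. The smaller of the two bounds is at most $3$, which proves (\ref{Hankel}).

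Let $c_k(n)$ be the Fourier transform of $c(n,\cdot,\cdot)$ in the last two variables. By hypothesis its Hankel matrix is positive semidefinite. So $c_k(n)$ is real for $n\neq0$, and $c_k(L-n)=\overline{c_k(n)}=c_k(n)$. Apply (\ref{Hankel}) and average over $k$. This shows that the part of $c$ supported on $x_1\neq0$ contributes at most $6c(e_1)$. The same argument applies to the parts supported on $x_1=0\neq x_2$ and on $x_1=x_2=0\neq x_3$.
\end{proof}

\end{document}
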